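\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tG}{\widetilde{\mathcal{G}}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\sEnd}{\mathcal{E}\mathit{nd}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
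\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjectureintro}{Conjecture}
\newtheorem{theoremintro}{Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[The Rickard and Suslin conjectures]{The Rickard and Suslin conjectures for modules of constant Jordan type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjectures of Rickard and of Suslin on modules of constant Jordan type over an elementary abelian $p$-group of rank $r\geq 2$. In Rickard's conjecture, we obtain the optimal divisor $p^{r-1}$ in place of $p$. We also prove the Carlson--Friedlander--Pevtsova conjecture on modules with a single block of size $2$.
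\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $E=\langle g_1,\dots,g_r\rangle$ be an elementary abelian $p$-group of rank $r$. Setting $x_i=g_i-1$, we have
\[
kE=k[x_1,\dots,x_r]/(x_1^p,\dots,x_r^p).
\]
Let $V$ be the span of the $x_i$, and write $\delta_i$ for a nilpotent Jordan block of size $i$. Following Carlson, Friedlander and Pevtsova \cite{cfp}, a finite-dimensional $kE$-module $M$ has \emph{constant Jordan type}
\[
a_1\delta_1+a_2\delta_2+\dots+a_p\delta_p
\]
if every non-zero $v\in V$ acts on $M$ with exactly $a_i$ blocks of size $i$. Dropping the last term gives the \emph{stable} type. These modules include the projective and the endotrivial ones. They produce vector bundles on $\PP^{r-1}$ \cite{fp11}, and every vector bundle is obtained from one of them, up to a Frobenius pullback \cite{bp12}.

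For $r=1$ all types occur. For $r\geq2$, deciding which types occur is a basic problem of the theory, and three restrictions have been conjectured.

\begin{conjectureintro}[{\cite[Section 9]{cfp}, \cite{ben14}, \cite{book}}]\label{conj}
Let $r\geq 2$, and let $M$ be a $kE$-module of constant Jordan type $\sum a_i\delta_i$.
\begin{enumerate}
\item \textup{(Rickard)} If $a_j=0$ for some $j\geq1$, then $p$ divides $\sum_{i>j}a_i$.
\item \textup{(Suslin)} If $2\leq \ell\leq p-1$ and $a_\ell\neq0$, then $a_{\ell-1}\neq0$ or $a_{\ell+1}\neq 0$.
\item \textup{(Carlson--Friedlander--Pevtsova)} If $p\geq5$ and the stable type of $M$ is $a_1\delta_1+\delta_2$, then $a_1\geq r-1$.
\end{enumerate}
\end{conjectureintro}

We call an index $j\geq 1$ with $a_j=0$ a \emph{gap}. The closest earlier results that we know of are due to Benson.

\begin{theoremintro}\label{th:known}
In the setting of Conjecture \ref{conj}:
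\begin{enumerate}
\item If $a_1=0$, then $p$ divides the total number of blocks \textup{(\cite{ben14})}.
\item The stable type of $M$ is not $\delta_\ell$ with $2\leq \ell\leq p-2$ \textup{(\cite{ben10})}.
\item If $\sum_{i<p}ia_i\leq\min(r-1,p-2)$, then $a_2=\dots=a_{p-1}=0$ \textup{(\cite{ben13})}.
\end{enumerate}
\end{theoremintro}

The first statement is Rickard's conjecture for $j=1$, and taking syzygies gives the case $j=p-1$. The last one yields $a_1\geq r-2$ in part (3) of the conjecture, provided that $p\geq a_1+4$. Baland \cite{bal11} restricted the stable types with two blocks. Further cases, obtained with Chern classes, are collected in \cite{book}.

Our language comes from Hilbert--Kunz theory. A Jordan type is an element of the Han--Monsky ring \cite{hm}. In his work on the Watanabe--Yoshida conjecture, Castillo-Rey \cite{cr} uses orthogonality relations in this ring to isolate a few critical coefficients of a complicated element, so that the others never have to be computed. We also isolate a few coefficients, but in a family over $\PP^{r-1}$, where they become vector bundles. There are three steps.
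\begin{enumerate}
\item At a gap, two consecutive coordinates of the type agree. We isolate them, and show that the Koszul homology of the resulting bundle has a connection (Proposition \ref{pr:connection}).
\item We show that a coherent sheaf on $\PP^{r-1}$ with a connection, integrable or not, is a Frobenius pullback in the Grothendieck group (Proposition \ref{pr:descent}).
\item In the square of the type, we isolate the five coefficients that link $\delta_\ell$ to itself and to its neighbours. They form an extension that receives a map from the Euler sequence (Proposition \ref{pr:extension}).
\end{enumerate}

The first two steps give a stronger statement than Rickard predicted.

\begin{maintheorem}[Theorem \ref{th:rickard}]\label{mainA}
Let $r\geq2$, and let $M$ be a $kE$-module of constant Jordan type $\sum a_i\delta_i$. If $j$ is a gap, then
\[
\sum_{i>j}a_i\equiv 0 \pmod{p^{r-1}}.
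\]
In particular, Rickard's conjecture holds.
\end{maintheorem}

The exponent cannot be improved, since $kE$ has type $p^{r-1}\delta_p$. The third step settles the other two conjectures.

\begin{maintheorem}[Theorem \ref{th:suslin}]\label{mainB}
Suslin's conjecture holds for every $p$ and every $r\geq2$.
\end{maintheorem}

\begin{maintheorem}[Theorem \ref{th:cfp}]\label{mainC}
Let $r\geq2$, and let $M$ be a $kE$-module of constant Jordan type $\sum a_i\delta_i$. If $2\leq\ell\leq p-2$ and $p\nmid a_\ell$, then
\[
a_\ell\cdot\max(a_{\ell-1},a_{\ell+1})\geq r-1.
\]
In particular, the Carlson--Friedlander--Pevtsova conjecture holds for every $p\geq 5$.
\end{maintheorem}

The relations $x_i^p=0$ play no role in the proofs, so we work with arbitrary commuting nilpotent operators. Section \ref{sec:hm} contains what we need about the Han--Monsky ring, and passes from single Jordan types to families. Theorem \ref{mainA} is proved in Section \ref{sec:gap}, and Theorems \ref{mainB} and \ref{mainC} in Section \ref{sec:neighbours}. These two sections are independent of each other. In Section \ref{sec:revisit} we return to the question of which types occur.

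\section{The Han--Monsky ring and families of \texorpdfstring{$k$}{k}-objects}\label{sec:hm}

We recall the ring and its coordinates in \S\ref{ss:def}, and describe the endomorphisms of a $k$-object in \S\ref{ss:end}. In \S\ref{ss:families}, we attach a family of $k$-objects to a module of constant Jordan type.

\subsection{Definitions}\label{ss:def}
Our notation is that of \cite{hm} and \cite{cr}.

\begin{definition}[Han--Monsky ring]
A \emph{$k$-object} is a finite-dimensional $k[T]$-module on which $T$ is nilpotent. The \emph{Han--Monsky ring} $\Gamma$ is the Grothendieck ring of $k$-objects under $\oplus$ and $\otimes_k$, where $T$ acts on a tensor product by $T\otimes1+1\otimes T$. The objects $\delta_i=k[T]/(T^i)$, $i\geq1$, form a $\mathbb{Z}$-basis. We put $\delta_0=0$ and
\[
\lambda_i=(-1)^i(\delta_{i+1}-\delta_i),\qquad i\geq0.
\]
The linear map $\alpha\colon\Gamma\to\mathbb{Z}$ is given on $k$-objects by $\alpha(N)=\dim_kN/TN$.
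\end{definition}

\begin{lemma}[\cite{hm}]\label{lm:coordinates}
The $\lambda_i$ are orthonormal for the pairing $(\xi,\eta)\mapsto\alpha(\xi\eta)$. If $N=\sum a_i\delta_i$, then
\[
c_j(N):=(-1)^j\alpha(\lambda_jN)=\sum_{i>j}a_i.
\]
\end{lemma}
\begin{proof}
We have $\alpha(\delta_i\delta_j)=\dim_k k[u,v]/(u^i,v^j,u+v)=\min(i,j)$. Hence $(-1)^j\alpha(\lambda_j\delta_i)$ is $1$ if $i>j$, and $0$ otherwise. Both claims follow by linearity.
\end{proof}

Thus $j$ is a gap exactly when $c_{j-1}=c_j$, and Rickard's conjecture concerns this common value.

\begin{remark}
In \cite{cr}, coefficients are extracted with orthogonal idempotents of $\Gamma\otimes\mathbb{Q}$. We use the $\lambda_j$ instead, because the coefficient $c_j(N)$ is the dimension of a functor of $N$, namely $N/(\ker T^j+TN)$. This is what allows us to extract it in a family.
\end{remark}

\subsection{Endomorphisms of a \texorpdfstring{$k$}{k}-object}\label{ss:end}
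Let $R$ be a commutative $k$-algebra, and let $N=\bigoplus_i R^{a_i}\otimes_k\delta_i$, a finite sum. The multiplicity of $\delta_i$ is recovered by
\[
H_i(N):=\frac{\ker T^i}{\ker T^{i-1}+T\ker T^{i+1}}\cong R^{a_i}.
\]
The algebra $A=\End_{R[T]}(N)$ acts on each $H_i(N)$. It is the kernel of $[T,-]$ on $\End_R(N)$. For $R=k$, the latter is a $k$-object whose class in $\Gamma$ is $N^2$.

A basis of $\Hom_{k[T]}(\delta_c,\delta_b)$ is given by the maps $1\mapsto T^e$ with $\max(0,b-c)\leq e<b$. We give such a map the \emph{weight} $w=2e+c-b$. Tensoring it with all $a_b\times a_c$ matrices over $R$ gives a free submodule $A^w_{b,c}\subset A$ of rank $a_ba_c$. We set $A^w_{b,c}=0$ if there is no map of weight $w$. Then
\begin{equation}\label{eq:weights}
A=\bigoplus_{b,c,w}A^w_{b,c},\qquad
A^w_{b,c}A^{w'}_{c,d}\subset A^{w+w'}_{b,d},\qquad
A^w_{b,c}=0\ \text{ unless }\ w\in|b-c|+2\mathbb{Z}_{\geq0}.
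\end{equation}
The action of $\varphi\in A$ on $H_i(N)$ is given by its component in $A^0_{i,i}$. Multiplication by $T$ raises weights by $2$, and it maps $A^0_{i,i}$ isomorphically onto $A^2_{i,i}$ when $i\geq2$.

We need a second orthogonality relation. It is the trace form of the fact that $\delta_1$ occurs in $\delta_i\delta_j$ exactly when $i=j$ and $p\nmid i$. The argument goes back to Benson and Carlson \cite{bc}.

\begin{lemma}\label{lm:orthogonality}
Suppose that $\varphi\in A$ has the form $[B,T]$ with $B\in\End_R(N)$. Then $\varphi$ acts as zero on $H_i(N)$ whenever $p\nmid i$.
\end{lemma}
\begin{proof}
Only the components of weight zero contribute to the trace of an element $\chi\in A$, so
\[
\tr(\chi)=\sum_b b\cdot\tr\big(\chi\mid H_b(N)\big).
\]
Let $\psi\in A^0_{i,i}$. Since $\psi$ commutes with $T$, the element $\psi\varphi=[\psi B,T]$ has trace zero. Therefore $i\cdot\tr(\psi\varphi\mid H_i(N))=0$. The action of $\psi$ on $H_i(N)$ is an arbitrary matrix, and the claim follows.
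\end{proof}

\subsection{Families of constant Jordan type}\label{ss:families}

\begin{notation}
From here to the end of Section \ref{sec:neighbours}, $V$ is a vector space with basis $x_1,\dots,x_r$, where $r\geq 2$. We fix a finite-dimensional $k[x_1,\dots,x_r]$-module $M$ on which the $x_i$ are nilpotent. We assume that the $k$-object $M$ with $T$-action $v$ has the same class $\sum a_i\delta_i\in\Gamma$ for all non-zero $v\in V$, and we write $c_j=\sum_{i>j}a_i$.

Let $\PP$ be the projective space of lines in $V$, of dimension $n=r-1$. We write $\OO$ for its structure sheaf and $\Omega$ for its cotangent bundle. The Euler sequence is
\begin{equation}\label{eq:euler}
0\longrightarrow\OO(-1)\longrightarrow V\otimes\OO\longrightarrow\cQ\longrightarrow0,
\end{equation}
and $\Omega\cong\cQ^\vee(-1)$. The letter $\theta$ always denotes a local generator of $\OO(-1)$. Being a local section of $V\otimes\OO$, it acts on $\cM=M\otimes\OO$. Put
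\[
\cK_i=\ker\theta^i,\qquad \cI_i=\im\theta^i,\qquad \cH_i=\cK_i/(\cK_{i-1}+\theta\cK_{i+1}).
\]
These sheaves do not depend on the choice of $\theta$, and $V$ acts on each of them.
\end{notation}

Up to twist, the $\cH_i$ are the bundles studied in \cite{bp12}. The next lemma is standard.

\begin{lemma}\label{lm:splitting}
Locally on $\PP$, there is an isomorphism $\bigoplus_i\OO^{a_i}\otimes_k\delta_i\cong\cM$ that carries $T$ to $\theta$. In particular, $\cH_i$ is a vector bundle of rank $a_i$.
\end{lemma}
\begin{proof}
Each $\theta^i$ has constant rank and $\PP$ is reduced. Hence $\cK_i$ is a subbundle, whose fibre at a point is the kernel of $\theta^i$ at that point. Choose a Jordan decomposition at a closed point, and lift a generator of each block of size $i$ to a local section of $\cK_i$. This defines an $\OO[T]$-linear map $\bigoplus_i\OO^{a_i}\otimes\delta_i\to\cM$. It is an isomorphism at the chosen point, hence near it.
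\end{proof}

We call such an isomorphism a \emph{splitting}. Since $\cM$ and $V\otimes\OO$ are trivial bundles, a local vector field $\partial$ acts on their sections. On $\cM$, this action commutes with $V$.

\begin{lemma}\label{lm:derivatives}
The following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every local vector field $\partial$ and $i\geq0$, we have $\partial\cK_i\subset\cK_{i+1}$ and $\partial\cI_{i+1}\subset\cI_i$.
\item If $p\nmid i$, then $V$ acts as zero on $\cH_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sections $\theta$ and $\partial\theta$ of $V\otimes\OO$ commute on $\cM$. Hence
\[
\partial(\theta^{i+1}m)=(i+1)(\partial\theta)\theta^im+\theta^{i+1}\partial m,
\]
which gives both inclusions in (a).

For (b), after renumbering we may work in the chart with coordinates $t_1,\dots,t_n$ where $\theta=t_1x_1+\dots+t_nx_n+x_r$. A splitting writes $\theta=gJg^{-1}$, with $g$ an invertible matrix of functions and $J$ a constant matrix. For $s\leq n$, differentiation gives
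\[
x_s=\frac{\partial\theta}{\partial t_s}=\Big[\frac{\partial g}{\partial t_s}\,g^{-1},\,\theta\Big].
\]
So $x_s$ kills $\cH_i$ by Lemma \ref{lm:orthogonality}. Since $\theta$ kills $\cH_i$, so does $x_r$.
\end{proof}

\section{On the number of blocks above a gap}\label{sec:gap}

Throughout this section, $j\geq1$ is an index with $a_j=0$. In \S\ref{ss:koszul} we construct sheaves with connections whose alternating sum is $\pm c_j$ times the class of a point. In \S\ref{ss:descent} we study the classes of such sheaves, and in \S\ref{ss:congruence} we combine the two results.

\subsection{The Koszul complex of the critical coefficients}\label{ss:koszul}
Define
\[
\tG=\cM/(\cK_{j-1}+\cI_2),\qquad \cG=\cM/(\cK_j+\cI_1),
\]
and write $u\mapsto\bar u$ for the projection $\tG\to\cG$. The sheaf $\tG$ keeps the two coordinates $c_{j-1}=c_j$ and discards the rest of the type.

\begin{lemma}\label{lm:critical}
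The sheaves $\tG$ and $\cG$ have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Locally, $\tG\cong\OO^{c_j}\otimes\delta_2$ and $\cG=\tG/\theta\tG$. In particular, $\cG$ is a vector bundle of rank $c_j$, and the kernel of $\theta$ on $\tG$ is $\theta\tG$.
\item A local vector field $\partial$ induces a $k$-linear map $\partial\colon\tG\to\cG$. It commutes with $V$, and $\partial(fu)=\partial(f)\bar u+f\partial u$ for $f\in\OO$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lm:splitting}, we may check (a) on one block $\delta_i$, and $i\neq j$ by hypothesis. If $i\leq j-1$, the block is killed by $T^{j-1}$, so it contributes nothing to either sheaf. If $i\geq j+1$, then $\ker T^{j-1}\subset T^2\delta_i$ and $\ker T^j\subset T\delta_i$. So the block contributes $\delta_2$ to $\tG$ and $\delta_1$ to $\cG$.

Part (b) holds because $\partial(\cK_{j-1}+\cI_2)\subset\cK_j+\cI_1$, by Lemma \ref{lm:derivatives}(a).
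\end{proof}

Since $\theta$ kills $\cG$, the action of $V\otimes\OO$ on $\cG$ factors through $\cQ$. We therefore have two Koszul complexes,
\[
\tC_s=\tG\otimes_k\Lambda^sV\qquad\text{and}\qquad C_s=\cG\otimes_\OO\Lambda^s\cQ,
\]
both with the differential
\[
\kappa(u\otimes v_1\wedge\dots\wedge v_s)=\sum_{i=1}^s(-1)^{i-1}v_iu\otimes v_1\wedge\dots\wedge\widehat{v_i}\wedge\dots\wedge v_s.
\]
Let $\pi\colon\tC\to C$ be the natural surjective chain map, and let $\cT_s=H_s(C)$ be the homology sheaves.

By a \emph{connection} on a coherent sheaf $\cT$ we mean a $k$-linear map $\nabla\colon\cT\to\cT\otimes\Omega$ that satisfies the Leibniz rule. We do not require it to be integrable.

\begin{proposition}\label{pr:connection}
Each $\cT_s$ has a connection.
\end{proposition}
\begin{proof}
We work with local sections. Let $\varepsilon\colon\tC_s\to\tC_{s+1}$ be exterior multiplication on the left by $\theta\in V\otimes\OO$. We keep the symbol $\theta$ for its action on the factor $\tG$. Then
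\begin{equation}\label{eq:homotopy}
\kappa\varepsilon+\varepsilon\kappa=\theta,\qquad \ker\pi=\theta\tC+\varepsilon\tC.
\end{equation}
On $\tC/\varepsilon\tC=\tG\otimes\Lambda^\bullet\cQ$, the kernel of $\theta$ equals its image, by Lemma \ref{lm:critical}(a). Hence
\begin{equation}\label{eq:flat}
\theta w\in\varepsilon\tC\quad\Longrightarrow\quad\pi w=0.
\end{equation}

For a local vector field $\partial$, let $D\colon\tC\to C$ be the map $\partial\otimes1\colon\tC\to\cG\otimes_k\Lambda^\bullet V$ followed by the projection to $C$. By Lemma \ref{lm:critical}(b),
\begin{equation}\label{eq:D}
D\kappa=\kappa D,\qquad D(fw)=\partial(f)\pi w+fDw,\qquad D(\varepsilon w)=(\partial\theta)\wedge\pi w.
\end{equation}
For the last identity, write $\theta=\sum f_ix_i$, apply the second identity, and use that $\theta$ maps to zero in $\cQ$.

Consider the $\OO$-submodule
\[
Z_s=\{z\in\tC_s:\kappa z\in\varepsilon\tC\}.
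\]
It does not depend on the choice of $\theta$, and it contains all boundaries. We make three claims.
\begin{enumerate}
\item \emph{The map $\pi$ sends $Z_s$ onto the cycles of $C_s$.} The image consists of cycles because $\pi\varepsilon=0$. Conversely, suppose that $\pi z$ is a cycle. By \eqref{eq:homotopy} we can write $\kappa z=\theta u+\varepsilon w$. Then $\kappa(z-\varepsilon u)=\varepsilon(w+\kappa u)$. So $z-\varepsilon u$ lies in $Z_s$, and it has the same image as $z$.

\item \emph{If $z\in Z_s$, then $Dz$ is a cycle.} Write $\kappa z=\varepsilon w$. Applying $\kappa$ gives $\theta w=\varepsilon\kappa w$, so $\pi w=0$ by \eqref{eq:flat}. By \eqref{eq:D}, $\kappa Dz=(\partial\theta)\wedge\pi w=0$.

\item \emph{If $z\in Z_s$ and $\pi z$ is a boundary, then $Dz$ is a boundary.} Since $D$ is a chain map, we may change $z$ by boundaries. As $\pi$ is surjective, we may thus assume that $\pi z=0$, so that $z\in\theta u+\varepsilon\tC$ for some $u$. Subtracting $\kappa\varepsilon u$, we may assume that $z=\varepsilon w$. Now $\theta w=\kappa z+\varepsilon\kappa w$ lies in $\varepsilon\tC$. Hence $\pi w=0$ by \eqref{eq:flat}, and $Dz=0$ by \eqref{eq:D}.
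\end{enumerate}
It follows that
\[
\nabla_\partial[\pi z]=[Dz],\qquad z\in Z_s,
\]
is a well-defined operator on $\cT_s$. It is $\OO$-linear in $\partial$, and it satisfies the Leibniz rule by \eqref{eq:D}. None of $Z_s$, $\pi$ and $D$ depends on $\theta$, so these local operators define a connection on all of $\PP$.
\end{proof}

\begin{example}
Let $r=2$, $M=kE$ and $1\leq j\leq p-1$. Then $\cQ=\OO(1)$ and $\cG=\bigoplus_{i=0}^{p-1}\OO(i)$. The differential $\cG(1)\to\cG$ identifies the summands $\OO(1),\dots,\OO(p-1)$ on the two sides. So $\cT_0=\OO$ and $\cT_1=\OO(p)$, both of which are Frobenius pullbacks. The bundle $\cG$ itself has no connection.
\end{example}

\subsection{Connections on projective space}\label{ss:descent}
Let $F\colon\PP\to\PP$ be the Frobenius morphism. It is flat, so $F^*$ acts on the Grothendieck group $K_0(\PP)$ of coherent sheaves. The curvature of a connection on $\cT$ is an $\OO$-linear map $\cT\to\cT\otimes\Omega^2$. When it vanishes, the $p$-curvature is an $\OO$-linear map $\cT\to\cT\otimes F^*\Omega$. We use the following form of Cartier descent.

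\begin{theorem}[Cartier, {\cite[Theorem 5.1]{katz}}]\label{th:cartier}
If a coherent sheaf on a smooth $k$-variety has a connection with zero curvature and zero $p$-curvature, then it is the Frobenius pullback of a coherent sheaf.
\end{theorem}

Our connections need not satisfy these hypotheses. We first deal with sheaves of finite length.

\begin{lemma}\label{lm:finite}
If a sheaf of finite length on $\PP$ has a connection, then its length is divisible by $p^n$.
\end{lemma}
\begin{proof}
We may assume that the sheaf is supported at the origin of a chart with coordinates $t_1,\dots,t_n$. The operators $\nabla_i=\nabla_{\partial/\partial t_i}$ commute with $t_1^p,\dots,t_n^p$. Filtering by the powers of the ideal $(t_1^p,\dots,t_n^p)$, we reduce to a module $N$ over $R=k[t_1,\dots,t_n]/(t_1^p,\dots,t_n^p)$. It suffices to show that $N$ is free.

Let $u_1,\dots,u_m$ be minimal generators, and suppose that there is a non-zero relation $\sum f_su_s=0$. Its \emph{order} is the lowest degree of a monomial occurring in the $f_s$. Choose a relation of the least possible order $\nu$. The generators are minimal, so $\nu\geq1$. Every non-zero form of positive degree in $R$ has a non-zero partial derivative. So there is an $i$ such that some $\partial f_s/\partial t_i$ has order $\nu-1$. Applying $\nabla_i$ gives
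\[
\sum_s\frac{\partial f_s}{\partial t_i}u_s+\sum_sf_s\nabla_iu_s=0.
\]
When the second sum is expanded in the generators, its coefficients have order at least $\nu$. We obtain a relation of order $\nu-1$, a contradiction.
\end{proof}

\begin{proposition}\label{pr:descent}
If a coherent sheaf $\cT$ on $\PP$ has a connection, then $[\cT]\in F^*K_0(\PP)$.
\end{proposition}
\begin{proof}
We use three standard facts from \cite[Sections 1.1--1.3]{hl}. A coherent sheaf has a torsion filtration, whose factors are pure of increasing dimension. A pure sheaf has a Harder--Narasimhan filtration, whose factors are semistable with decreasing reduced Hilbert polynomials. Finally, there are no non-zero maps from a semistable sheaf to a semistable sheaf of the same dimension and smaller reduced Hilbert polynomial.

For any subsheaf $\cT'\subset\cT$, the connection induces an $\OO$-linear map $\cT'\to(\cT/\cT')\otimes\Omega$. Now $\Omega$ is a subbundle of $\OO(-1)^{r}$. So the connection preserves $\cT'$ whenever
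\[
\Hom\big(\cT',(\cT/\cT')(-1)\big)=0.
\]
This applies to the terms of the torsion filtration. If $\cT$ is pure of positive dimension, it also applies to the terms of the Harder--Narasimhan filtration, because a negative twist lowers the reduced Hilbert polynomial. The factors of these filtrations inherit connections, so two cases remain.

If $\cT$ has finite length, then $[\cT]$ is a multiple of $p^n[\OO_{\mathrm{pt}}]=F^*[\OO_{\mathrm{pt}}]$, by Lemma \ref{lm:finite}.

If $\cT$ is semistable of positive dimension, then $\Hom(\cT,\cT(-m))=0$ for all $m>0$. The bundle $\Omega^2$ is a subbundle of a sum of copies of $\OO(-2)$, and $F^*\Omega$ is a subbundle of $\OO(-p)^r$. Hence the curvature vanishes, and then so does the $p$-curvature. Theorem \ref{th:cartier} finishes the proof.
\end{proof}

\subsection{The main congruence}\label{ss:congruence}

\begin{theorem}\label{th:rickard}
If $a_j=0$, then $p^{r-1}$ divides $c_j=\sum_{i>j}a_i$.
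\end{theorem}
\begin{proof}
A non-zero vector of $V$ gives a section of $\cQ$ that vanishes at one reduced point. Its Koszul resolution shows that $\sum_s(-1)^s[\Lambda^s\cQ^\vee]=[\OO_{\mathrm{pt}}]$. Since $\Lambda^s\cQ\cong\Lambda^{n-s}\cQ^\vee\otimes\OO(1)$ and $\cG$ has rank $c_j$, we get
\[
\sum_s(-1)^s[\cT_s]=\sum_s(-1)^s[\cG\otimes\Lambda^s\cQ]=(-1)^nc_j[\OO_{\mathrm{pt}}].
\]
By Propositions \ref{pr:connection} and \ref{pr:descent}, there is a class $\xi\in K_0(\PP)$ with $F^*\xi=c_j[\OO_{\mathrm{pt}}]$.

Recall that $K_0(\PP)=\mathbb{Z}[u]/(u^{n+1})$, where $u=1-[\OO(-1)]$ and $u^n=[\OO_{\mathrm{pt}}]$. We have $F^*u=1-(1-u)^p$, so $F^*u^i\equiv p^iu^i$ modulo $u^{i+1}$. Thus $F^*$ preserves the lowest power of $u$ that occurs in a class. It follows that $\xi=mu^n$ for some integer $m$, and so $c_j=mp^n$.
\end{proof}

\section{On the neighbours of a block}\label{sec:neighbours}

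We now fix a size $\ell\geq2$. In \S\ref{ss:extension} we extract a small subquotient from the endomorphisms of $\cM$ and compare it with the Euler sequence. Theorems \ref{mainB} and \ref{mainC} are deduced from this comparison in \S\ref{ss:suslin} and \S\ref{ss:cfp}.

\subsection{The critical coefficients of the endomorphism algebra}\label{ss:extension}

\begin{proposition}\label{pr:extension}
Assume that $p\nmid i$ for each $i\in\{\ell-1,\ell,\ell+1\}$ with $a_i\neq0$. Then there is a commutative diagram of vector bundles with exact rows
\[
\begin{tikzcd}
0\arrow[r]&\OO(-1)\arrow[r]\arrow[d,"\mathrm{id}_{\cH_\ell}\otimes1"']&V\otimes\OO\arrow[r]\arrow[d]&\cQ\arrow[r]\arrow[d,"(\beta_\sigma)"]&0\\
0\arrow[r]&\sEnd(\cH_\ell)(-1)\arrow[r]&\cE\arrow[r]&\bigoplus_{\sigma}\cB_\sigma\arrow[r]&0.
\end{tikzcd}
\]
There are four summands $\cB_\sigma$. Two have rank $a_\ell a_{\ell-1}$, and two have rank $a_\ell a_{\ell+1}$.
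\end{proposition}
\begin{proof}
Let $\cA$ be the sheaf of endomorphisms of $\cM$ that commute with $\theta$. A local splitting decomposes it into pieces $\cA^w_{b,c}$, as in \eqref{eq:weights}. Consider the following sets of indices $(b,c;w)$:
\begin{align*}
\Sigma_0&=\{(\ell-1,\ell-1;0),\ (\ell,\ell;0),\ (\ell+1,\ell+1;0)\},\\
\Sigma_1&=\{(\ell,\ell-1;1),\ (\ell-1,\ell;1),\ (\ell,\ell+1;1),\ (\ell+1,\ell;1)\},\\
\Sigma_2&=\{(\ell,\ell;2)\}.
\end{align*}
For a set of indices $\Sigma$, let $\cJ(\Sigma)$ be the sum of the pieces whose index is \emph{not} in $\Sigma$.

Let $\Sigma$ be one of the sets $\Sigma_0$, $\Sigma_0\cup\{\sigma\}$ with $\sigma\in\Sigma_1$, or $\Sigma_0\cup\Sigma_1\cup\Sigma_2$. We claim that if a product of two non-zero pieces has its index in $\Sigma$, then so do both factors. Weights are non-negative and additive, so this is immediate when one factor has weight zero. The only other possibility is a product $\cA^1_{\ell,c}\cA^1_{c,\ell}$, and then $c=\ell\pm1$ by \eqref{eq:weights}. This proves the claim, and so $\cJ(\Sigma)$ is a two-sided ideal of $\cA$.

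Two splittings for the same $\theta$ differ by a unit of $\cA$, so their decompositions are conjugate. A two-sided ideal is invariant under conjugation. Moreover, the pieces do not change if we multiply $\theta$ by a unit and keep the generators of the blocks. Hence the ideals $\cJ(\Sigma)$ are defined globally. Put
\[
\cE=\cJ(\Sigma_0)/\cJ(\Sigma_0\cup\Sigma_1\cup\Sigma_2),\qquad
\cB_\sigma=\cJ(\Sigma_0)/\cJ(\Sigma_0\cup\{\sigma\})\quad(\sigma\in\Sigma_1).
\]
Locally, $\cB_\sigma$ is the piece with index $\sigma$, so it has the stated rank. Likewise, the map $\cE\to\bigoplus\cB_\sigma$ is onto, and its kernel is locally $\cA^2_{\ell,\ell}=\theta\cA^0_{\ell,\ell}$.

Consider the global map $\cA(-1)\to\cE$ given by $\varphi\otimes\theta\mapsto\theta\varphi$. Since $\theta$ has weight $2$, the class of $\theta\varphi$ depends only on the action of $\varphi$ on $\cH_\ell$. As $\ell\geq2$, this map identifies $\sEnd(\cH_\ell)(-1)$ with the kernel just described. This gives the bottom row.

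The action of $V$ on $\cM$ commutes with $\theta$, so it defines a map $V\otimes\OO\to\cA$. By Lemma \ref{lm:derivatives}(b) and our hypothesis, its image lies in $\cJ(\Sigma_0)$. This gives the middle vertical arrow. It sends $\theta$ to $\theta\cdot\mathrm{id}$, so the left square commutes, and the right arrow is induced.
\end{proof}

\subsection{Suslin's conjecture}\label{ss:suslin}

\begin{theorem}\label{th:suslin}
Let $\ell\geq2$ be prime to $p$. If $a_{\ell-1}=a_{\ell+1}=0$, then $a_\ell=0$.
\end{theorem}
\begin{proof}
Proposition \ref{pr:extension} applies, and all the $\cB_\sigma$ vanish. Hence $\cE=\sEnd(\cH_\ell)(-1)$, and each $x_i$ gives a global homomorphism $\varphi_i\colon\cH_\ell\to\cH_\ell(-1)$. Let $X_1,\dots,X_r\in H^0(\PP,\OO(1))$ be the coordinates dual to the $x_i$. The commutativity of the left square says that
\[
\sum_{i=1}^rX_i\varphi_i=\mathrm{id}_{\cH_\ell}.
\]
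Suppose that $a_\ell\neq0$, and restrict to a line in $\PP$. By Grothendieck's theorem, $\cH_\ell$ becomes a non-zero direct sum of line bundles. A summand of the largest degree has no non-zero map to $\cH_\ell(-1)$. It is therefore killed by every $\varphi_i$, which contradicts the displayed identity.
\end{proof}

\begin{remark}
The module $kE$ shows that the hypothesis $p\nmid\ell$ is needed.
\end{remark}

\subsection{The Carlson--Friedlander--Pevtsova conjecture}\label{ss:cfp}
Let $h\in\Ext^1(\cQ,\OO(-1))=H^1(\PP,\Omega)$ be the class of \eqref{eq:euler}. Up to sign, it is the hyperplane class in Hodge cohomology. In every characteristic,
\begin{equation}\label{eq:hodge}
H^1(\PP,\Omega)=k\cdot h\qquad\text{and}\qquad 0\neq h^n\in H^n(\PP,\Omega^n).
\end{equation}

\begin{lemma}\label{lm:rank}
Let $\beta\colon\mathcal{F}\to\Omega$ be a map of vector bundles on $\PP$ that is non-zero on $H^1$. Then $\mathcal{F}$ has rank at least $n$.
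\end{lemma}
\begin{proof}
By \eqref{eq:hodge}, there is a class $e\in H^1(\PP,\mathcal{F})$ that maps to $h$. Then $\Lambda^n\beta$ sends the cup power $e^n\in H^n(\PP,\Lambda^n\mathcal{F})$ to $h^n\neq0$. Hence $\Lambda^n\mathcal{F}\neq0$.
\end{proof}

\begin{theorem}\label{th:cfp}
Let $\ell\geq2$, and suppose that $p\nmid(\ell-1)\ell(\ell+1)a_\ell$. Then
\[
a_\ell\cdot\max(a_{\ell-1},a_{\ell+1})\geq r-1.
\]
In particular, if $p\geq5$, $a_2=1$ and $a_3=0$, then $a_1\geq r-1$.
\end{theorem}
\begin{proof}
Push out the bottom row in Proposition \ref{pr:extension} along the trace $\sEnd(\cH_\ell)(-1)\to\OO(-1)$. We obtain an extension of $\bigoplus\cB_\sigma$ by $\OO(-1)$, that is, four classes
\[
e_\sigma\in\Ext^1(\cB_\sigma,\OO(-1))=H^1(\PP,\cB_\sigma^\vee(-1)).
\]
The Euler sequence maps to this extension, and the map on $\OO(-1)$ is multiplication by $\tr(\mathrm{id}_{\cH_\ell})=a_\ell$. Therefore
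\[
a_\ell h=\sum_\sigma\beta_\sigma^*(e_\sigma).
\]
The left side is non-zero. So, for some $\sigma$, the map $\cB_\sigma^\vee(-1)\to\cQ^\vee(-1)=\Omega$ induced by $\beta_\sigma$ is non-zero on $H^1$. By Lemma \ref{lm:rank}, this $\cB_\sigma$ has rank at least $n=r-1$.
\end{proof}

\begin{remark}
The module $k[x_1,\dots,x_r]/(x_1,\dots,x_r)^2$ has constant Jordan type $(r-1)\delta_1+\delta_2$, so the bound is attained.
\end{remark}

\section{Revisiting the realization problem}\label{sec:revisit}

We return to $kE$-modules, with $r\geq2$, and give two consequences of Theorem \ref{mainA}. The stable type of a module always determines its dimension modulo $p$. When there is a gap, it determines the dimension modulo the order of the group.

\begin{corollary}\label{cor:dimension}
Let $M$ be a $kE$-module of constant Jordan type $\sum a_i\delta_i$, with $a_j=0$ for some $1\leq j\leq p-1$. Then
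\[
\dim_kM\equiv\sum_{i<j}ia_i-\sum_{j<i<p}(p-i)a_i\pmod{|E|}.
\]
\end{corollary}
\begin{proof}
The difference of the two sides is $pc_j$, which is divisible by $p^r$ by Theorem \ref{th:rickard}.
\end{proof}

For odd $p$ and the stable types $\delta_1$ and $\delta_{p-1}$, this is the familiar congruence $\dim_kM\equiv\pm1\pmod{|E|}$ for endotrivial modules.

We can also decide which types with few blocks occur in rank two. The modules used for the existence part are modules with the equal images property of Carlson, Friedlander and Suslin \cite{cfs}.

\begin{corollary}\label{cor:small}
Let $a_1,\dots,a_t\geq0$ be integers, with $t\leq p$ and $a_t>0$. Assume that $\sum_{i\geq2}a_i<p^{r-1}$. If $\sum a_i\delta_i$ is the type of a $kE$-module of constant Jordan type, then $a_i>0$ for every $1\leq i\leq t$. For $r=2$, the converse holds.
\end{corollary}
\begin{proof}
A gap $j<t$ would give $0<c_j\leq c_1<p^{r-1}$, against Theorem \ref{th:rickard}.

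Conversely, let $r=2$, and suppose that all the $a_i$ are positive. Then $c_0>c_1>\dots>c_t=0$. Put $M=\bigoplus_{i=0}^{t}k^{c_i}$, and let $x_1,x_2\colon k^{c_i}\to k^{c_{i+1}}$ be the maps
\[
x_1(v_1,\dots,v_{c_i})=(v_1,\dots,v_{c_{i+1}}),\qquad
x_2(v_1,\dots,v_{c_i})=(v_2,\dots,v_{c_{i+1}+1}).
\]
They commute, and $x_1^p=x_2^p=0$ because $t\leq p$. Every non-zero $v\in V$ maps $k^{c_i}$ onto $k^{c_{i+1}}$, since its matrix is in echelon form. Hence $v^iM/v^{i+1}M$ has dimension $c_i$ for all $i$, and $M$ has constant Jordan type $\sum a_i\delta_i$.
\end{proof}

\begin{remark}
A standard example shows that the bound on the number of blocks is sharp in rank two, even for modules without blocks of size $p$. Let $p\geq5$, let $J$ be the radical of $kE$, and put $M=J^{p-2}/J^{p+1}$. This module is invariant under linear changes of $x_1,x_2$, so its Jordan type is constant. The action of $x_1$ on monomials shows that the type is $2\delta_2+(p-2)\delta_3$. There is a gap at $1$, with exactly $p$ blocks above it. The example also shows that two consecutive sizes can be enclosed by gaps, in contrast with Theorem \ref{mainB}.
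\end{remark}

\end{document}
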